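\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\LIS}{LIS}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\med}{med}

\title{Increasing subsequences of random walks in two and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the longest subsequence of an $n$-step random walk in $\R^d$, $d\ge2$, along which every coordinate increases. Angel, Balka, and Peres (2017) bounded its length above by $n^{1/2+o(1)}$, gave a lower bound of order $n^{1/3}$ in the plane, and asked for the true order of magnitude.

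We show that the length is $n^{\alpha_d+o(1)}$, where $\alpha_d$ is the same for all centered walks with isotropic covariance and finite moments. The number $\alpha_d$ is also the supremum of the Hausdorff dimensions of the sets on which $d$-dimensional Brownian motion is increasing. We prove that $1/3<\alpha_2<1/2$, so that neither of the earlier bounds is sharp, and that $\alpha_d\sim 1/d$ as $d\to\infty$. The planar upper bound comes from a quantitative form of the density argument which Borga, Gwynne, and Sun used for permutons built from SLE. We end with some open problems.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

For $x,y\in\R^d$, write $x\preceq y$ if $x^j\le y^j$ for every coordinate $j$. An \textbf{increasing subsequence} of a sequence of points in $\R^d$ is a subsequence which is non-decreasing for this partial order. We are interested in the case when the points are the successive positions of a random walk.

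\begin{defn}
For a sequence $S=(S_i)_{i\ge0}$ in $\R^d$, let $\LIS_n(S)$ be the largest $k$ for which there are integers $0\le i_1<\dots<i_k\le n$ with $S_{i_1}\preceq\dots\preceq S_{i_k}$.
\end{defn}

Angel, Balka, and Peres~\cite{ABP} proved that $\LIS_n(S)=n^{1/2+o(1)}$ for centered one-dimensional walks with finite positive variance. The exponent can be larger for heavy-tailed walks~\cite{PP}. For simple random walk in dimension $d\ge 2$, the paper~\cite{ABP} gives the following two bounds.
\begin{itemize}
\item Looking at a single coordinate shows that $\LIS_n(S)\le n^{1/2+o(1)}$ with high probability.
\item When $d=2$, the \textbf{greedy subsequence}, which always takes the first position lying above its current last point, shows that $\E[\LIS_n(S)]\ge cn^{1/3}$.
\end{itemize}
Finding the order of magnitude for $d\ge2$ is one of the open problems posed in~\cite{ABP}. To our knowledge, neither of these two exponents has been improved, and it was not known that $\LIS_n(S)$ has a growth exponent.

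In this paper we show that the exponent exists, that in the plane it lies strictly between $1/3$ and $1/2$, and that in high dimension it is asymptotic to $1/d$. We do not compute the exponent for any fixed $d\geq 2$, and the margins by which our proofs separate it from $1/3$ and $1/2$ are very small. Apart from standard facts about Brownian motion, the only external input is a strong approximation theorem (Theorem~\ref{thm-kmt}).

\subsection{Monotone sets and the density argument}\label{sec-density}

Throughout, $B$ is a standard Brownian motion in $\R^d$.

\begin{defn}
A set $A\subset[0,\infty)$ is \textbf{monotone} if $B_s\preceq B_t$ for all $s<t$ in $A$.
\end{defn}

Our starting point is an argument of Borga, Gwynne, and Sun~\cite[Section 3]{BGS}. They consider sets which two space-filling SLE curves visit in the same order, and show that every such set has zero Liouville quantum gravity mass. A set of positive mass would almost fill the small balls around its density points. By scale invariance, however, there are arbitrarily small balls in which the two orders disagree on a definite fraction of the mass. This leads to sublinear bounds for the longest increasing subsequences of Baxter and related permutations.

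If we apply this reasoning to Lebesgue measure on the time axis, we only obtain $\LIS_n(S)=o(n)$. We instead apply it in space. In the plane, the image of a monotone set lies on an increasing curve, which has finite length. Brownian motion doubles dimensions, so the exponent $1/2$ corresponds to an image of dimension one. Such an image should almost fill the curve at most scales, and at most scales the curve is almost straight. But Brownian motion is very unlikely to visit closely spaced points of a segment in their natural order.

Two new difficulties arise. The reference measure, namely length on the curve, depends on the monotone set, so the argument has to cover all increasing curves at once. We also need to gain a power of $n$. Section~\ref{sec-upper} deals with both by replacing the density theorem with a weight which contracts from one scale to the next.

\subsection{Main results}

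Once Section~\ref{sec-prelim} has been read, the four theorems below can be studied in any order.

\subsubsection{The exponent exists and is universal}

\begin{thm}\label{thm-exists}
For each $d\ge2$ there is a number $\alpha_d\in[0,1/2]$ with the following properties.
\begin{enumerate}[$(i)$]
\item Let $S$ be a random walk in $\R^d$ whose i.i.d.\ steps have mean zero, finite moments of all orders, and covariance equal to a positive multiple of the identity. Then a.s.
\[
\lim_{n\to\infty}\frac{\log\LIS_n(S)}{\log n}=\alpha_d .
\]
This remains true if every coordinate is required to increase strictly.
\item Almost surely, $\sup\{\dim_{\mathcal H}A: A\subset[0,1]\text{ is monotone}\}=\alpha_d$.
\end{enumerate}
\end{thm}

Part $(i)$ covers simple random walk on $\Z^d$. For $d=1$, the supremum in $(ii)$ equals $1/2$ by a theorem of Balka and Peres~\cite{BP}. See~\cite{ABMP} for more on restrictions of Brownian motion to random sets, including in higher dimensions. By $(ii)$, each of the next three theorems is also a statement about monotone sets.

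\subsubsection{The exponent is less than $1/2$}

\begin{thm}\label{thm-upper}
We have $\alpha_d\le\alpha_2<1/2$ for every $d\ge2$.
\end{thm}

Besides~\cite{BGS}, the proof borrows from several earlier works. Budzinski and S\'enizergues~\cite{BS} obtained a power saving for maximum agreement subtrees by accumulating a small loss over many scales. Aizenman and Burchard~\cite{AB} deduced dimension bounds for random curves from the sparsity of straight runs. Pemantle~\cite{Pem} bounded the probability that planar Brownian motion nearly covers a segment; we need only an easier, time-ordered estimate. Our bound on repeated visits to a ball is of the kind used by Kaufman~\cite{Kau} to prove dimension doubling.

\subsubsection{The greedy subsequence is not optimal}

\begin{thm}\label{thm-lower}
We have $\alpha_2>1/3$.
\end{thm}

The situation is thus different from dimension one, where the records of the walk already achieve the right exponent. Exponents strictly between the two elementary bounds also occur for walks with very heavy tails~\cite{PP} and for Brownian separable permutons~\cite{BDG}. The proofs there use an exact recursive decomposition of the permutation, which we do not have.

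\subsubsection{The exponent in high dimension}

\begin{thm}\label{thm-high}
For every $d\geq 2$ we have $\alpha_d\ge (d+4\log_2d+13)^{-1}$. Moreover, as $d\to\infty$,
\[
\alpha_d=\frac1d\Big(1+O\Big(\frac{\log d}{\sqrt d}\Big)\Big).
\]
\end{thm}

Informally, two increasing subsequences which are far apart in time can be joined with probability about $2^{-d}$. Doubling the length therefore costs a factor of about $2^d$ in time. The upper bound says that no other strategy does substantially better.

\section{Preliminaries}\label{sec-prelim}

\subsection{Brownian motion}

We write $\one=(1,\dots,1)$, $|x|$ for the Euclidean norm, and $|x|_1$ for the $\ell^1$ norm. The letters $c,C$ denote positive universal constants, which may change from line to line. An event depending on $T$ holds \textbf{with overwhelming probability} if the probability of its complement decays faster than every power of $T$.

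For an interval $I$, let $\osc(I)=\max_j\sup_{s,t\in I}|B^j_t-B^j_s|$. The reflection principle gives
\begin{equation}\label{eqn-osc}
\PP\big[\osc(I)\ge u\sqrt{|I|}\big]\le 2d\,e^{-u^2/8},\qquad u>0 .
\end{equation}
The following facts, as well as conformal invariance in the plane, can be found in~\cite{MP}.
\begin{itemize}
\item If $r<\rho<R$, planar Brownian motion started at distance $\rho$ from a point reaches distance $R$ from that point before distance $r$ with probability $\log(\rho/r)/\log(R/r)$. We call this the \textbf{annulus formula}.
\item If $X$ is a linear Brownian motion from $0$, then $W=-\int\operatorname{sgn}(X)\,dX$ is a linear Brownian motion and $|X_t|=\max_{s\le t}W_s-W_t$ for all $t$. We call this \textbf{L\'evy's theorem}.
\end{itemize}

\begin{thm}[Einmahl~\cite{Ein}]\label{thm-kmt}
Let $S$ be a random walk in $\R^d$ whose i.i.d.\ steps have mean zero, identity covariance, and a finite moment of order $p\ge4$. Then $S$ and $B$ can be coupled so that a.s.\ $|S_n-B_n|=O(n^{1/p})$.
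\end{thm}

\subsection{Chains and admissible sets}

We will bound $\LIS_n(S)$ between two Brownian quantities. The first asks for an increase with room to spare, and the second tolerates small decreases.

\begin{defn}
A finite set $\{t_1<\dots<t_k\}$ is a \textbf{chain} if $B_{t_{i+1}}-B_{t_i}\succeq\one$ for each $i<k$. We write $N(I)$ for the largest size of a chain in the interval $I$, and $N(T)=N([0,T])$.
\end{defn}

\begin{defn}
Let $H\subset\{1,\dots,d\}$. A finite set $A$ is \textbf{$H$-admissible} if, for all $s<t$ in $A$,
\[
t-s\ge1,\qquad B_t-B_s\succeq-\one,\qquad B^j_t-B^j_s\le3\quad\text{for all } j\in H .
\]
We write $N_H(T)$ for the largest size of an $H$-admissible subset of $[0,T]$.
\end{defn}

Note that $1\le N(I)\le1+\osc(I)$. We define
\begin{equation}\label{eqn-alpha}
\alpha_d:=\limsup_{T\to\infty}\frac{\log\E[N(T)]}{\log T}\in[0,1/2].
\end{equation}
Forgetting a coordinate shows that $\alpha_{d+1}\le\alpha_d$.

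For a random positive integer $X$, let $\med X$ be the largest integer $k$ with $\PP[X\ge k]\ge1/2$. The next lemma is the Brownian version of a submultiplicative tail bound used in~\cite{ABP}.

\begin{lem}\label{lem-tail}
Let $T>0$ and let $X$ be $N(T)$ or $N_H(T)$. Then $\PP[X\ge2i\med X]\le2^{-i}$ for each integer $i\ge1$. Consequently,
\[
\tfrac12\med X\le\E[X]\le C\med X\qquad\text{and}\qquad \E[X^q]^{1/q}\le Cq\,\E[X]\quad\text{for all }q\ge1 .
\]
\end{lem}

\begin{proof}
Let $k=\med X+1\le 2\med X$, so that $\PP[X\ge k]<1/2$. Set $\tau_0=0$. Let $\tau_l$ be the first $t$ such that $[\tau_{l-1},t]$ contains a chain (resp.\ an $H$-admissible set) of size $k$. Both properties depend only on increments and pass to subsets. So if $X\ge ik$, then $\tau_l-\tau_{l-1}\le T$ for $l=1,\dots,i$. By the strong Markov property this has probability at most $2^{-i}$. The upper bounds on the moments follow by integration, and $\E[X]\ge\frac12\med X$ is Markov's inequality.
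\end{proof}

In particular, the mean in~\eqref{eqn-alpha} can be replaced by the median. Furthermore, for each $\ep>0$,
\begin{equation}\label{eqn-N-upper}
N(T)\le T^{\alpha_d+\ep}\quad\text{with overwhelming probability.}
\end{equation}

\section{The exponent exists and is universal}

This section contains the proof of Theorem~\ref{thm-exists}. We fix $d$ and write $\alpha=\alpha_d$. We first show that long chains at one scale produce long chains at every scale. We then show that admissible sets are not much larger than chains.

\subsection{Constructing monotone Cantor sets}

Given integers $b,k\geq 2$, we define good intervals recursively. Every closed interval is \textbf{$0$-good}. An interval $I$ is \textbf{$(n+1)$-good} if, after cutting it into $b$ equal closed subintervals, we can find $n$-good subintervals $J_1,\dots,J_k$, listed from left to right, such that
\begin{equation}\label{eqn-siblings}
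B_t-B_s\succeq\sqrt{|I|/b}\;\one\qquad\text{for all } i<k,\ s\in J_i,\ t\in J_{i+1}.
\end{equation}
This event depends only on the increments of $B$ in $I$, and its probability does not depend on $I$.

\begin{lem}\label{lem-good}
For each $\beta\in(0,\alpha)$ there are $b$ and $k\ge b^\beta$ such that, for every $n$, an interval is $n$-good with probability at least $1/2$.
\end{lem}

\begin{proof}
For an integer $T$, let $k=\med N(T)$, $\ell=\lceil\log^2T\rceil$, and $b=2(9\ell^2T+\ell+1)$. By~\eqref{eqn-alpha}, there are arbitrarily large $T$ for which $k\ge b^\beta$. Assume that the claim holds for $n$, and consider the following events.
\begin{enumerate}[$(a)$]
\item There are times $t_1<\dots<t_k$ in $[0,9\ell^2T]$ with $B_{t_{i+1}}-B_{t_i}\succeq3\ell\one$.
\item Among any $\ell$ consecutive intervals $[i,i+1]\subset[0,b]$ with $i\in\Z$, at least one is $n$-good.
\item Each subinterval of $[0,b]$ of length $\ell+1$ has oscillation at most $\ell$.
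\end{enumerate}
By scaling, $(a)$ has probability at least $1/2$. Event $(b)$ fails with probability at most $b2^{-\ell}$, and $(c)$ holds with overwhelming probability by~\eqref{eqn-osc}. So for $T$ large, not depending on $n$, all three hold with probability at least $1/3$.

On this event, choose an $n$-good unit interval $J_i\subset[t_i,t_i+\ell+1]$ with integer endpoints. By $(a)$ and $(c)$ we have $t_{i+1}>t_i+\ell+1$, and $B_t-B_s\succeq\ell\one$ for $s\in J_i$ and $t\in J_{i+1}$. Hence the first half of $[0,b]$ contains a family satisfying~\eqref{eqn-siblings} with probability at least $1/3$. The same holds, independently, for the second half. So $[0,b]$ is $(n+1)$-good with probability at least $5/9$.
\end{proof}

\begin{prop}\label{prop-cantor}
For each $\ep>0$, we have $N(T)\ge T^{\alpha-\ep}$ with overwhelming probability. Moreover, a.s.\ there is a monotone set $A\subset[0,1]$ with $\dim_{\mathcal H}A\ge\alpha-\ep$.
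\end{prop}

\begin{proof}
We may assume that $\ep<\alpha$. Apply Lemma~\ref{lem-good} with $\beta=\alpha-\ep/2$. If $[0,b^n]$ is $n$-good, then we get a chain of size $k^n$ by picking one point in each selected unit interval. Take the largest $n$ with $b^n\le T/\log^2T$. Then $[0,T]$ contains $\lfloor\log^2T\rfloor$ intervals of length $b^n$ with disjoint interiors. With overwhelming probability one of them is $n$-good, which proves the first assertion.

An $(n+1)$-good interval is $n$-good. So an interval is $n$-good for all $n$ with probability at least $1/2$, and a.s.\ one of the intervals $[2^{-i},2^{1-i}]$, $i\geq 1$, has this property. There are finitely many choices for $J_1,\dots,J_k$, so such an interval has $k$ subintervals which satisfy~\eqref{eqn-siblings} and are again $n$-good for all $n$. Iterating produces a Cantor set $A$, which is monotone by~\eqref{eqn-siblings}. Give mass $k^{-n}$ to each selected interval of generation $n$. The mass distribution principle yields $\dim_{\mathcal H}A\ge\log k/\log b\ge\beta$.
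\end{proof}

\subsection{Admissible sets are not much larger than chains}

Along an admissible set, some coordinates may stay nearly constant for a long time. So we cannot extract a chain simply by thinning the set. The next lemma handles constant coordinates by using L\'evy's theorem to turn visits to a level into records.

Let $N'_H(T)$ be the largest size of an $H$-admissible set $A\subset[0,T]$ such that $B^j_t-B^j_s\ge1$ for all $j\notin H$ and all $s<t$ in $A$.

\begin{lem}\label{lem-levy}
For each $H$ and each $\ep>0$, we have $N'_H(T)\le T^{\alpha+\ep}$ with overwhelming probability.
\end{lem}

\begin{proof}
Let $\ell=\lceil\log^2T\rceil$. With overwhelming probability, each unit interval in $[0,T+1]$ has oscillation at most $\ell-3$. We restart $B$ at the integer $\lfloor\min A\rfloor$ and take a union bound over this integer. It then suffices to consider sets $A$ on which $|B^j|\le\ell$ for each $j\in H$.

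Let $W^j=B^j$ for $j\notin H$, and let $W^j$ be obtained from $B^j$ by L\'evy's theorem for $j\in H$. Then $W$ is a standard Brownian motion in $\R^d$. For $j\in H$, the coordinate $W^j$ is within $\ell$ of its running maximum $\overline W^j$ at each time of $A$.

Fix $j\in H$ and an integer $i\in[0,T+1]$. Let $\sigma_1$ be the first time $t\ge i$ at which $\overline W^j_t-W^j_t\le\ell$, and let $\sigma_{n+1}$ be the first such time $t\ge\sigma_n+\ell^2$. By the strong Markov property, except on an event of probability $e^{-c\ell}$ there is an $n\le\ell$ with
\begin{equation}\label{eqn-jump}
W^j_{\sigma_n+\ell^2}-W^j_{\sigma_n}\ge3\ell .
\end{equation}
With overwhelming probability this holds for all $i$ and $j$, and we assume so from now on.

Let $t_0<\dots<t_m$ be points of $A$, where $m=\ell^4$, and take $i=\lceil t_0\rceil$. These points are $1$-separated, so induction gives $\sigma_n\le t_{1+(n-1)\ell^2}$ for $n\le \ell$. Hence $\sigma_\ell+\ell^2\le t_m$. For $n$ as in~\eqref{eqn-jump},
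\[
W^j_{t_m}\ge\overline W^j_{t_m}-\ell\ge W^j_{\sigma_n}+2\ell\ge\overline W^j_{\sigma_n}+\ell\ge W^j_{t_0}+\ell .
\]
So keeping every $\ell^4$-th point of $A$ leaves a chain for $W$. We conclude by applying~\eqref{eqn-N-upper} to $W$.
\end{proof}

\begin{prop}\label{prop-admissible}
For each $H$ and each $\ep>0$, we have $N_H(T)\le T^{\alpha+\ep}$ with overwhelming probability.
\end{prop}

\begin{proof}
Let $a_H=\limsup_{T\to\infty}\log\E[N_H(T)]/\log T\le1$. By Lemma~\ref{lem-tail}, it is enough to prove that $a_H\le\alpha$. We use downward induction on $H$. If $H=\{1,\dots,d\}$, then $N_H=N'_H$ and Lemma~\ref{lem-levy} applies. Now let $H$ be a proper subset, assume the claim for all larger sets, and suppose that $a:=a_H>\alpha$.

Let $A\subset[0,T]$ be $H$-admissible. Going from left to right, cut $A$ into consecutive \emph{pieces}, each as long as possible subject to being $(H\cup\{j\})$-admissible for some $j\notin H$. Let $u<u'$ be the first points of two consecutive pieces. By maximality, for each $j\notin H$ there are $s<t$ in $A\cap[u,u']$ with $B^j_t-B^j_s>3$. It follows that $B^j_{u'}-B^j_u>1$. So the number of pieces is at most $N'_H(T)$.

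Say that a piece has \emph{type $1$} if its diameter is less than $2$, and \emph{type $h$} if its diameter lies in $[h,2h)$, for $h=2,4,8,\dots$. With overwhelming probability, the following hold for all $A$ and all types $h\le T$.
\begin{itemize}
\item There are at most $T^{\alpha+\ep}$ pieces. This is Lemma~\ref{lem-levy}.
\item There are at most $(T/h)^aT^\ep$ pieces of type $h$. Indeed, their first points are $h$-separated. After division by $h$, they form an $H$-admissible set for the Brownian motion $h^{-1/2}B_{h\,\cdot}$, and Lemma~\ref{lem-tail} applies.
\item Each piece of type $h$ has at most $h^\alpha T^\ep$ points. This follows from the induction hypothesis and Lemma~\ref{lem-tail}, applied in each interval $[ih,(i+3)h]$ with $i\in\Z\cap[0,T/h]$.
\end{itemize}
Since $\min\{x,y\}\le x^{\alpha/a}y^{1-\alpha/a}$, on this event
\[
N_H(T)\le T^{2\ep}\sum_h h^\alpha\min\{(T/h)^a,T^\alpha\}\le(1+\log_2T)\,T^{2\alpha-\alpha^2/a+2\ep}.
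\]
We always have $N_H(T)\le T+1$, so taking expectations and letting $\ep\to0$ gives $a\le2\alpha-\alpha^2/a$. This says that $(a-\alpha)^2\le0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-exists}]
For $(i)$, we may assume that the covariance is the identity. Fix $\ep\in(0,1/4)$. By Theorem~\ref{thm-kmt} and~\eqref{eqn-osc}, there is a coupling in which a.s.\ $\sup_{t\le n}|S_{\lfloor t\rfloor}-B_t|\le n^\ep/3$ for all large $n$. Let $T=n^{1-2\ep}$, and define $N(T)$ and $N_\emptyset(T)$ using the Brownian motion $t\mapsto n^{-\ep}B_{n^{2\ep}t}$.

Each chain in $[0,T]$ gives a subsequence of $S$ of the same length which increases strictly in every coordinate. Conversely, take an increasing subsequence of $S$, keep every $\lceil n^{2\ep}\rceil$-th index, and divide these indices by $n^{2\ep}$. The result is $\emptyset$-admissible. So for large $n$, both the weak and the strict version of $\LIS_n(S)$ lie between $N(T)$ and $\lceil n^{2\ep}\rceil N_\emptyset(T)$. Now apply Propositions~\ref{prop-cantor} and~\ref{prop-admissible} and the Borel--Cantelli lemma, and let $\ep\to0$.

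The lower bound in $(ii)$ is part of Proposition~\ref{prop-cantor}. For the upper bound, note that a $2^{-n}$-separated monotone subset of $[0,1]$ becomes an $\emptyset$-admissible subset of $[0,2^n]$ under Brownian scaling. By Proposition~\ref{prop-admissible}, a.s.\ for all large $n$ every such set has at most $2^{n(\alpha+\ep)}$ points. Hence a.s.\ every monotone subset of $[0,1]$ has upper Minkowski dimension at most $\alpha$.
\end{proof}

\section{The exponent is less than $1/2$}\label{sec-upper}

We now take $d=2$ and prove Theorem~\ref{thm-upper}, following the outline in Section~\ref{sec-density}.

\subsection{Core argument}

Fix a large integer $k$. Every inequality below is asserted for all $k$ larger than a universal constant. Set
\[
K=k^{20},\qquad\Lambda=k^{10},\qquad g=k^{-5},\qquad\eta=\frac g{2\Lambda}.
\]
The \textbf{intervals of level $n$} are the intervals $[iK^{-2n},(i+1)K^{-2n})\subset[0,1)$ with $i\in\Z$. Each has $K^2$ \textbf{children} at the next level. We write $r(I)=\sqrt{|I|}$, so that $r(J)=r(I)/K$ when $J$ is a child of $I$.

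\begin{defn}
A \textbf{straight run} of length $m$ and step $v\in\R^2$ is a sequence of times $t_1\le\dots\le t_m$ such that, for some $z\in\R^2$,
\[
|B_{t_i}-z-iv|\le|v|/k,\qquad i=1,\dots,m .
\]
Let $I$ be an interval of some level, and let $r=r(I)$.
\begin{itemize}
\item $I$ is \textbf{crowded} if some closed ball of radius $r/K$ is visited by $B$ during more than $\Lambda$ children of $I$.
\item $I$ is \textbf{irregular} if it contains a straight run of length $k$ with $|v|\ge k^{-12}r$, or if it has a child $J$ with $\osc(J)>k^6r(J)$.
\end{itemize}
\end{defn}

These properties do not refer to any particular monotone set. The only probabilistic input of the argument is that they are rare along every line of descent.

\begin{lem}\label{lem-rare}
For each $n\ge1$, the following holds with probability at least $1-3K^{-n}$. We have $\osc([0,1])\le kn$. Each interval $I$ of level $n$ satisfies $\osc(I)\le kn\,r(I)$. Moreover, among the $n$ strict ancestors of each such $I$, at most $k^{-6}n$ are crowded and at most $n/10$ are irregular.
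\end{lem}

Lemma~\ref{lem-rare} is proved in Section~\ref{sec-estimates}. We now define the weight. For $x\in[0,\infty)^2$, let
\[
\varphi(x)=2|x|_1-|x| .
\]
This function is superadditive on the quadrant, and $|x|_1\le\varphi(x)\le2|x|_1$. Fix a finite monotone set $A\subset[0,1)$. For an interval $I$ which meets $A$, let
\[
\Delta(I)=B_{\max(A\cap I)}-B_{\min(A\cap I)},\qquad\Phi(I)=\varphi(\Delta(I))+\eta\,r(I).
\]
On passing from $I$ to its children, the total of the first term drops if the image of $A$ has holes or bends. The total of the second term drops if the image is much smaller than $r(I)$.

\begin{lem}\label{lem-contract}
For each $I$ which meets $A$, we have $\sum_J\Phi(J)\le\lambda(I)\Phi(I)$. Here the sum is over the children of $I$ which meet $A$, and
\[
\lambda(I)=\begin{cases}
K&\text{if $I$ is crowded,}\\
1+g/2&\text{if $I$ is irregular and not crowded,}\\
1-g/4&\text{otherwise.}
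\end{cases}
\]
\end{lem}

\begin{proof}
Write $r=r(I)$, $\Delta=\Delta(I)$, and $L=|\Delta|_1$. List the values of $B$ at the first and last points of $A$ in each child, in time order, as $p_0\preceq\dots\preceq p_m$. The successive differences are the vectors $\Delta(J)$ together with the increments between consecutive children, which we call \emph{holes}. Since $|\cdot|_1$ is additive on the quadrant,
\begin{equation}\label{eqn-deficit}
D:=\varphi(\Delta)-\sum_J\varphi(\Delta(J))=\sum_{\text{holes }x}\varphi(x)+\Big(\sum_{i=1}^m|p_i-p_{i-1}|-|\Delta|\Big)\ge0 .
\end{equation}

\noindent\textit{Step 1: counting children.} There are at most $K^2$ children, so $\sum_J\Phi(J)\le\varphi(\Delta)+\eta Kr\le K\Phi(I)$. This settles the crowded case.

Assume from now on that $I$ is not crowded. The $\ell^1$ distance between two points of $B(A\cap I)$ is the difference of their coordinate sums. So $B(A\cap I)$ is covered by at most $KL/r+1$ balls of radius $r/K$, and at most $\Lambda(KL/r+1)$ children meet $A$. Using $\eta\Lambda=g/2$ and $\Lambda/K\le1/4$, we get
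\begin{equation}\label{eqn-balance}
\sum_J\Phi(J)\le\Phi(I)-D+\tfrac12gL-\tfrac34\eta r .
\end{equation}
Since $L\le\Phi(I)$, this settles the second case.

\medskip
\noindent\textit{Step 2: a small deficit forces a straight run.} Assume also that $I$ is not irregular. We claim that
\begin{equation}\label{eqn-claim}
L>\frac r{4\Lambda}\quad\Longrightarrow\quad D\ge gL .
\end{equation}
Suppose instead that $L>r/(4\Lambda)$ and $D<gL$. Then $|\Delta|>r/(8\Lambda)$ and $D<2g|\Delta|$. By~\eqref{eqn-deficit}, each hole has length at most $2g|\Delta|$. Each child satisfies $|\Delta(J)|\le2k^6r/K\le16k^{-4}|\Delta|$. Hence $|p_i-p_{i-1}|\le16k^{-4}|\Delta|$ for all $i$.

Again by~\eqref{eqn-deficit}, we have $|p_i-p_0|+|p_m-p_i|\le(1+2g)|\Delta|$. So each $p_i$ is within distance $2\sqrt g\,|\Delta|$ of the line through $p_0$ and $p_m$.

For $l=1,\dots,k$, take the first $p_i$ such that the component of $p_i-p_0$ in the direction of $\Delta$ is at least $l|\Delta|/k$. Its distance from $p_0+l\Delta/k$ is at most
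\[
(16k^{-4}+2k^{-5/2})|\Delta|\le k^{-2}|\Delta| .
\]
The corresponding times form a straight run of length $k$ and step $v=\Delta/k$, and $|v|\ge k^{-12}r$. This contradicts the assumption that $I$ is not irregular, and proves~\eqref{eqn-claim}.

\medskip
\noindent\textit{Step 3: conclusion.} If $L\le r/(4\Lambda)$, then $gL\le\eta r/2$. Together with~\eqref{eqn-claim}, this shows that $gL\le D+\eta r/2$ whatever the value of $L$. Substituting in~\eqref{eqn-balance} and using $\varphi(\Delta)\le2L$, we obtain
\[
\sum_J\Phi(J)\le\Phi(I)-\tfrac12gL-\tfrac14\eta r\le(1-g/4)\Phi(I).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-upper}]
Work on the event of Lemma~\ref{lem-rare}, and let $A\subset[0,1)$ be any non-empty finite monotone set. For an interval $I$ of level $n$, let $\Pi(I)$ be the product of $\lambda$ over its strict ancestors. At least $4n/5$ of these are neither crowded nor irregular, so
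\[
\Pi(I)\le\exp\Big(k^{-6}n\log K+\frac{gn}{20}-\frac{gn}5\Big)\le e^{-gn/10}.
\]
By Lemma~\ref{lem-contract} and induction on the level, $\sum_I\Phi(I)/\Pi(I)\le\Phi([0,1))\le4kn+1$. The sum is over the intervals of level $n$ which meet $A$, and each of them has $\Phi(I)\ge\eta K^{-n}$. So the number of such intervals is at most $\eta^{-1}(4kn+1)K^ne^{-gn/10}$.

Suppose now that the increments of $B$ between consecutive points of $A$ are $\succeq K^{-n}\one$. Then each interval of level $n$ contains at most $kn+1$ points of $A$. By Brownian scaling,
\[
\med N(K^{2n})\le 1+\eta^{-1}(4kn+1)(kn+1)K^ne^{-gn/10}.
\]
Since $N(T)$ is non-decreasing in $T$, it follows that $\alpha_2\le\frac12-\frac g{20\log K}$.
\end{proof}

\subsection{Proofs of the Brownian estimates}\label{sec-estimates}

We still have to prove Lemma~\ref{lem-rare}. We start with two estimates at a single scale.

\begin{lem}\label{lem-crowded}
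The probability that some closed unit ball is visited during at least $\Lambda/2$ of the intervals $[i,i+1)$, $i=0,\dots,K^2-1$, is at most $e^{-k^9}$.
\end{lem}

\begin{proof}
Each unit ball lies in a closed ball $U$ of radius $2$ centered at a point of $\Z^2$. Started in $U$, the motion is at distance at least $4$ from the center at time $1$ with probability at least $c$. By the annulus formula, it then reaches distance $K^2$ before returning to $U$ with probability at least $c/\log K$. By~\eqref{eqn-osc}, the probability of reaching distance $K^2$ by time $K^2$ is at most $Ce^{-cK^2}$. So the motion avoids $U$ throughout $[1,K^2]$ with probability at least $c/\log K$.

Suppose that $U$ is visited during at least $\Lambda/2$ of the intervals. Then the first visit is followed by at least $\Lambda/4-1$ further visits, each at least one time unit after the previous one. The expected number of balls $U$ visited by time $K^2$ is at most $CK^2$. By the strong Markov property, the probability in the statement is at most $CK^2(1-c/\log K)^{\Lambda/4-1}\le e^{-k^9}$.
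\end{proof}

\begin{lem}\label{lem-straight}
The probability that $[0,1]$ contains a straight run of length $\lfloor k/3\rfloor$ with $|v|\ge k^{-12}$ is at most $e^{-ck}$.
\end{lem}

\begin{proof}
By~\eqref{eqn-osc} we may restrict to the event that $\sup_{t\le1}|B_t|\le k$. Then the parameters of a straight run satisfy $|v|\le3k$ and $|z|\le5k$. Round them to points $z',v'$ of $k^{-16}\Z^2$. There are at most $k^C$ possible pairs, and $k^{-13}\le|v'|\le4k$. The motion visits the balls $U_i$ of radius $3|v'|/k$ centered at $z'+iv'$ in order, and up to time $1$ it stays at distance less than $10k$ from each center.

Fix $(z',v')$. Each point of $U_i$ is at distance between $|v'|/2$ and $8k$ from the center of $U_{i+1}$. By the annulus formula, a motion started in $U_i$ reaches distance $10k$ from that center before hitting $U_{i+1}$ with probability at least
\[
\frac{\log(k/6)}{\log(10k^{15}/3)}\ge\frac1{20}.
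\]
The strong Markov property and a union bound give the estimate $k^C(19/20)^{\lfloor k/3\rfloor-1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-rare}]
Fix an interval $I_n$ of level $n$, with ancestors $I_0\supset\dots\supset I_{n-1}$, and let $r_j=K^{-j}$. For $j<n$, the set $I_j\setminus I_{j+1}$ consists of two possibly empty intervals $P_j,P'_j$, which we call its \emph{sides}. Define the following events.
\begin{itemize}
\item $E_j$: some ball of radius $r_{j+1}$ is visited during at least $\Lambda/2$ children of $I_j$ which all lie in the same side.
\item $F_j$: one of the sides contains either a straight run of length $\lfloor k/3\rfloor$ with $|v|\ge k^{-12}r_j$, or a child of $I_j$ with oscillation larger than $k^6r_{j+1}$.
\end{itemize}
These events depend only on the increments of $B$ within $P_j$ and within $P_j'$. They are therefore independent for different $j$. By scaling, Lemmas~\ref{lem-crowded} and~\ref{lem-straight}, and~\eqref{eqn-osc}, we have $\PP[E_j]\le e^{-k^8}$ and $\PP[F_j]\le e^{-\sqrt k}$. Hence
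\begin{align}
\PP\big[\text{more than $k^{-6}n$ of the $E_j$ occur}\big]&\le2^ne^{-k^2n}\le K^{-3n},\label{eqn-E}\\
\PP\big[\text{more than $n/20$ of the $F_j$ occur}\big]&\le2^ne^{-\sqrt k\,n/20}\le K^{-3n}.\label{eqn-F}
\end{align}

Next, let $X_j=(\osc(P_j)+\osc(P_j'))/r_j$ for $j<n$, and let $X_n=\osc(I_n)/r_n$. These variables are independent, and $\E[e^{X_j}]\le C$. Since $\osc(I_j)\le\sum_{i\ge j}r_iX_i$,
\begin{equation}\label{eqn-X}
\PP\Big[\sum_{j=0}^n\frac{\osc(I_j)}{r_j}>kn\Big]\le\PP\Big[2\sum_{j=0}^nX_j>kn\Big]\le C^{n+1}e^{-kn/2}\le K^{-3n}.
\end{equation}

Suppose that none of the events in~\eqref{eqn-E}--\eqref{eqn-X} occurs. The two oscillation bounds in the lemma are then immediate. If $I_j$ is crowded, then $E_j$ occurs, which bounds the number of crowded ancestors.

At most $k^{-5}n\le n/20$ indices $j$ satisfy $\osc(I_{j+1})>k^6r_{j+1}$. Consider any other $j$. In a straight run with $|v|\ge k^{-12}r_j$, distinct positions are at least $k^8r_{j+1}/2$ apart. So at most one time of such a run lies in $I_{j+1}$. If the run has length $k$, one side therefore contains at least $(k-1)/2$ consecutive times of it. Thus $F_j$ occurs whenever $I_j$ is irregular, and at most $n/10$ ancestors are irregular.

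A union bound over the $K^{2n}$ choices of $I_n$ completes the proof.
\end{proof}

\section{The greedy subsequence is not optimal}

We keep $d=2$ and prove Theorem~\ref{thm-lower}. The greedy chain sometimes jumps far to the right. It then ignores everything which the motion does to its left, although the motion may build a much longer chain there. We show that this improves the greedy chain by a constant factor at each scale, and that the improvements multiply.

\subsection{The greedy chain}

Let $G_0=0$ and $G_{i+1}=\inf\{t>G_i:B_t\succeq B_{G_i}+\one\}$. The \textbf{$i$-th step} is the path of $B$ on $[G_{i-1},G_i]$, translated so that it starts at $0$. The steps are i.i.d.\ copies of Brownian motion stopped on hitting $Q=\one+[0,\infty)^2$. For $R\ge1$, let $U_R$ and $U_R'$ be the closed discs of radii $R$ and $2R$ centered at $(-5R,5R)$. They are disjoint from $Q$.

\begin{lem}\label{lem-wedge}
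The following hold for all $R\ge1$.
\begin{enumerate}[$(i)$]
\item $\PP[\sup_{t\le G_1}|B_t|>R]\le CR^{-2/3}$.
\item The motion hits $U_R$ before $Q$ with probability at least $cR^{-2/3}$.
\item Started anywhere in $U'_R$, the motion first hits $Q$ at a point with second coordinate at least $10R$ with probability at least $c$.
\end{enumerate}
Furthermore, there is a constant $C_0\ge1$ such that $R_m=C_0m^{3/2}$ satisfies
\begin{equation}\label{eqn-confine}
\PP\Big[\sup_{t\le G_{3m}}|B_t|< R_m\Big]\ge\frac9{10},\qquad m\ge1 .
\end{equation}
\end{lem}

\begin{proof}
The complement of $Q$ is a wedge of angle $3\pi/2$. After a translation and a rotation, the map $z\mapsto z^{2/3}$ sends it to the upper half-plane and sends the origin to $2^{1/3}i$. For $\rho\geq 2$, Brownian motion from this point reaches the circle of radius $\rho$ before the real line with probability at most $C/\rho$. It does so at an argument in $[\pi/4,3\pi/4]$ with probability at least $c/\rho$.

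By conformal invariance, the first of these bounds gives $(i)$. The discs $(U'_R-\one)/R$ have radius $2$ and lie in a fixed compact subset of the open wedge $\R^2\setminus[0,\infty)^2$. So the second bound, scaling, and Harnack's inequality give $(ii)$. Scaling and Harnack's inequality also give $(iii)$.

Let $D_i$ be the maximal distance from $0$ reached by the $i$-th step. By $(i)$, $\E[\min\{D_i,R\}]\le CR^{1/3}$. Markov's inequality yields $\PP[\sum_{i\le3m}D_i\ge R]\le CmR^{-2/3}$, which implies~\eqref{eqn-confine}.
\end{proof}

\subsection{Improving the greedy chain at every scale}

Let $V_m$ be the largest value of $|A|-1$ over chains $A$ with $\min A=0$ and $\max A=G_m$. Clearly $V_m\ge m$. By concatenating chains, we see that $V_{im}$ is at least a sum of $i$ independent copies of $V_m$. The next lemma says that, with positive probability, $m$ greedy steps do as well as $3m$ typically do.

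\begin{lem}\label{lem-detour}
There is a constant $p\in(0,1)$ such that, for every even $m\ge2$ and every $w>0$,
\[
\PP[V_{3m}\ge w]\ge1/2\quad\Longrightarrow\quad\PP[V_m\ge w]\ge p .
\]
\end{lem}

\begin{proof}
Let $R=R_m$. Call a step \emph{long} if its endpoint has first coordinate at least $10R$. Call a step \emph{rich} if the following three conditions hold.
\begin{enumerate}[$(a)$]
\item It hits $U_R$ before $Q$. Let $\sigma$ be the hitting time.
\item The motion $B_{\sigma+\cdot}-B_\sigma$ satisfies both $V_{3m}\ge w$ and the event in~\eqref{eqn-confine}.
\item Its endpoint has second coordinate at least $10R$.
\end{enumerate}
Given $(a)$, condition $(b)$ has probability at least $2/5$. When it holds, the step stays in $U'_R$ until the $3m$-th greedy time of the restarted motion, and in particular has not yet ended. By Lemma~\ref{lem-wedge} and the strong Markov property, a step is rich with probability at least $cR^{-2/3}$, which is of order $1/m$. By $(c)$ and the symmetry between the two coordinates, the same lower bound holds for the probability that a step is long.

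Hence, with probability at least a constant $p>0$, one of the first $m/2$ steps is long and the $j$-th step is rich for some $j\in(m/2,m]$. On this event, use coordinates centered at $B_{G_{j-1}}$. The long step gives $B_0\preceq(-10R,0)$, and $(c)$ gives $B_{G_m}\succeq(1,10R)$. By $(b)$, the interval $(G_{j-1},G_j)$ contains a chain of size at least $w+1$ whose image lies in $[-7R,-3R]\times[3R,7R]$. Adding the times $0$ and $G_m$ gives another chain, so $V_m\ge w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lower}]
Let $\delta=p/4$, fix an even integer $M\ge\delta^{-3}$, and set $w_n=((1+p/2)M)^n$. We prove by induction that
\begin{equation}\label{eqn-induct}
\E\big[\min\{V_{M^n},2w_n\}\big]\ge w_n .
\end{equation}
For $n=0$ this holds because $V_1\ge1$.

Assume~\eqref{eqn-induct} for $n$, and let $m=M^{n+1}$. The variable $\min\{V_{M^n},2w_n\}$ has variance at most $w_n^2$. Chebyshev's inequality, applied to sums of $M$ and of $3M$ independent copies, gives
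\begin{equation}\label{eqn-cheb}
\PP[V_m\ge(1-\delta)Mw_n]\ge1-\delta,\qquad\PP[V_{3m}\ge2Mw_n]\ge1-\frac3M\ge\frac12 .
\end{equation}
By Lemma~\ref{lem-detour}, $\PP[V_m\ge2Mw_n]\ge p$. Therefore
\[
\E\big[\min\{V_m,2w_{n+1}\}\big]\ge\int_0^{2Mw_n}\PP[V_m\ge u]\,du\ge\big((1-\delta)^2+p\big)Mw_n\ge w_{n+1},
\]
which completes the induction.

The exit time from the disc of radius $R_m$ has mean $R_m^2/2$. So~\eqref{eqn-confine} gives $\PP[G_m\le5R_m^2]\ge4/5$. Combining this with the first bound in~\eqref{eqn-cheb}, we get $\med N(5C_0^2M^{3n+3})\ge w_n$ for all $n$. Hence
\[
\alpha_2\ge\frac13+\frac{\log(1+p/2)}{3\log M}.\qedhere
\]
\end{proof}

\section{The exponent in high dimension}

Theorem~\ref{thm-high} is the combination of Propositions~\ref{prop-high-lower} and~\ref{prop-high-upper} below. We recall that the constant in Lemma~\ref{lem-tail} does not depend on $d$.

\subsection{Lower bound}

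\begin{prop}\label{prop-high-lower}
For each $d\ge2$, we have $\alpha_d\ge(d+4\log_2d+13)^{-1}$.
\end{prop}

\begin{proof}
Let $T\ge1$ and $k=\med N(T)$. By~\eqref{eqn-osc}, an interval of length $T$ contains a chain of size $k$ and has oscillation at most $4d\sqrt T$ with probability at least $1/4$.

Consider two intervals of length $T$, separated by a gap of length $81d^4T$. If $Z$ is a standard Gaussian variable, then the increment of $B$ across the gap is $\succeq9d\sqrt T\,\one$ with probability
\[
\PP[Z\ge1/d]^d\ge2^{-d}(1-1/d)^d\ge2^{-d-2}.
\]
When these three independent events occur, the union of the two chains is a chain. So $N(83d^4T)\ge2k$ with probability at least $2^{-d-6}$.

Making $2^{d+6}$ independent attempts gives $\med N(2^{d+13}d^4T)\ge2\med N(T)$. The proposition follows by iteration.
\end{proof}

\subsection{Upper bound}

We will bound a moment of $N(T)$ of order $q$ slightly smaller than $d$. Joining two chains multiplies this moment by at most $2^q$, which does not make up for a probability of order $2^{-d}$. So the moment is dominated by chains confined to a single short interval.

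\begin{prop}\label{prop-high-upper}
For all large $d$, we have $\alpha_d\le d^{-1}(1+C d^{-1/2}\log d)$.
\end{prop}

\begin{proof}
Let $K=2^{\lceil\sqrt d\rceil}$, $q=d-5\lceil\sqrt d\rceil$, and $F(T)=\E[N(T)^q]<\infty$. Cut $[0,T]$ into $K$ \emph{blocks} of length $u=T/K$. A \emph{gap} is a union of at least $d^4$ consecutive blocks. It is \emph{passable} if the increment of $B$ across it is $\succeq-2d\sqrt u\,\one$. A given gap is passable with probability at most
\[
\PP[Z\ge-2/d]^d\le(1/2+1/d)^d\le p_0:=8\cdot2^{-d}.
\]

\noindent\textit{Step 1: removing an exceptional event.} Let $E$ be the event that some block has oscillation larger than $d\sqrt u$, or that there are $d$ passable gaps with disjoint interiors. For large $d$,
\[
\PP[E]\le2dKe^{-d^2/8}+(K^2p_0)^d\le e^{-d^2/10}.
\]
By the Cauchy--Schwarz inequality, Lemma~\ref{lem-tail}, and Jensen's inequality,
\begin{equation}\label{eqn-bad}
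\E[N(T)^q;E]\le\big(Cq\,\E[N(T)]\big)^qe^{-d^2/20}\le\tfrac12F(T).
\end{equation}

\noindent\textit{Step 2: splitting a chain into clusters.} Assume that $E$ does not occur. Take a largest chain, and call a block \emph{occupied} if it meets this chain. If at least $d^4$ blocks lie strictly between two occupied blocks, then they form a passable gap.

Group the occupied blocks into clusters by cutting at each stretch of at least $d^4$ unoccupied blocks. Let $W_1,\dots,W_m$ be the convex hulls of the clusters. The $m-1$ gaps between them are passable, and $N(T)\le\sum_iN(W_i)$.

Each $W_i$ consists of at most $2d^5$ blocks. To see this, note that the indices of consecutive occupied blocks of a cluster differ by at most $d^4$. A longer cluster would therefore contain occupied blocks with indices $i_0<\dots<i_d$ such that $d^4<i_l-i_{l-1}\le2d^4$. This would give $d$ passable gaps with disjoint interiors.

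\medskip
\noindent\textit{Step 3: summing over clusters.} Let $T'=2d^5T/K$. For a deterministic choice of $W_1,\dots,W_m$, the increments across the gaps are independent of each other and of the variables $N(W_i)$. By Minkowski's inequality,
\[
\E\Big[\Big(\sum_{i=1}^mN(W_i)\Big)^q;\ \text{all $m-1$ gaps are passable}\Big]\le p_0^{m-1}m^qF(T').
\]
There are at most $2d^5K$ choices when $m=1$, and at most $K^{2m}$ in general. Since $m\le2^{m-1}$ and $2^qp_0=8K^{-5}$,
\[
\sum_{m\ge2}K^{2m}p_0^{m-1}m^q\le K^2\sum_{m\ge2}(8K^{-3})^{m-1}\le1 .
\]
Thus $\E[N(T)^q;E^c]\le3d^5K\,F(T')$. Together with~\eqref{eqn-bad}, this gives
\[
F(T)\le6d^5K\,F(2d^5T/K),\qquad T>0 .
\]
We iterate until the argument is at most $1$, and use $\E[N(T)]^q\le F(T)$. This yields
\[
\alpha_d\le\frac1q\cdot\frac{\log(6d^5K)}{\log(K/(2d^5))}=\frac1d\Big(1+O\Big(\frac{\log d}{\sqrt d}\Big)\Big).\qedhere
\]
\end{proof}

\section{Open problems}

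The main question left open is the value of the exponent. For Brownian separable permutons, the strict bounds of~\cite{BDG} were followed by an exact determination of the exponent~\cite{ABB}. We do not know of a comparable structure in our setting.

\begin{prob}
Compute $\alpha_2$, or at least bound it by explicit numbers well inside $(1/3,1/2)$.
\end{prob}

Our arguments lose factors of $n^{o(1)}$ in several places.

\begin{prob}
Does $n^{-\alpha_d}\LIS_n(S)$ converge in law to a non-degenerate limit for $d\ge2$?
\end{prob}

We used the higher moments of the steps only to couple the walk with Brownian motion. In dimension one, a finite variance suffices~\cite{ABP}.

\begin{prob}
Does Theorem~\ref{thm-exists} hold when the steps are only assumed to have a finite second moment?
\end{prob}

\begin{thebibliography}{99}

\bibitem{ABB} A.~Adhikari, J.~Borga, T.~Budzinski, W.~Da Silva, and D.~S\'enizergues. The longest increasing subsequence of Brownian separable permutons. Preprint, 2025.

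\bibitem{AB} M.~Aizenman and A.~Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99, 1999.

\bibitem{ABMP} O.~Angel, R.~Balka, A.~M\'ath\'e, and Y.~Peres. Restrictions of H\"older continuous functions. \emph{Trans. Amer. Math. Soc.} 370, 2018.

\bibitem{ABP} O.~Angel, R.~Balka, and Y.~Peres. Increasing subsequences of random walks. \emph{Math. Proc. Cambridge Philos. Soc.} 163, 2017.

\bibitem{BP} R.~Balka and Y.~Peres. Restrictions of Brownian motion. \emph{C. R. Math. Acad. Sci. Paris} 352, 2014.

\bibitem{BDG} J.~Borga, W.~Da Silva, and E.~Gwynne. Power-law bounds for increasing subsequences in Brownian separable permutons and homogeneous sets in Brownian cographons. \emph{Adv. Math.} 439, 2024.

\bibitem{BGS} J.~Borga, E.~Gwynne, and X.~Sun. Permutons, meanders, and SLE-decorated Liouville quantum gravity. arXiv:2207.02319, 2022.

\bibitem{BS} T.~Budzinski and D.~S\'enizergues. Maximum agreement subtrees and H\"older homeomorphisms between Brownian trees. \emph{J. \'Ec. polytech. Math.} 11, 2024.

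\bibitem{Ein} U.~Einmahl. Extensions of results of Koml\'os, Major, and Tusn\'ady to the multivariate case. \emph{J. Multivariate Anal.} 28, 1989.

\bibitem{Kau} R.~Kaufman. Une propri\'et\'e m\'etrique du mouvement brownien. \emph{C. R. Acad. Sci. Paris S\'er. A} 268, 1969.

\bibitem{MP} P.~M\"orters and Y.~Peres. \emph{Brownian Motion}. Cambridge University Press, 2010.

\bibitem{Pem} R.~Pemantle. The probability that Brownian motion almost contains a line. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33, 1997.

\bibitem{PP} R.~Pemantle and Y.~Peres. Non-universality for longest increasing subsequence of a random walk. \emph{ALEA Lat. Am. J. Probab. Math. Stat.} 14, 2017.

\end{thebibliography}

\end{document}
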